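\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Green functions on surfaces of constant curvature]{Green functions and their critical points on surfaces of constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a flat torus, the Green function has at most $5$ critical points by a theorem of Lin and Wang (Ann. Math. 2010). Chen, Fu and Lin (arXiv 2025) obtained the bound $10$ for a sum of two Green functions, and conjectured that all critical points are non-degenerate when this bound is reached.

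In this paper we treat a real linear combination of Green functions with $n$ poles and nonzero total weight, on a closed oriented surface of any genus $\gamma$ with constant curvature. If $2\gamma-2+n>0$, we show that there are at most $5(2\gamma-2+n)$ critical points, even when they are counted with multiplicity, and that this bound is attained for every $(\gamma,n)$. The conjecture of Chen, Fu and Lin follows, and so does the sharp bound $10\gamma-5$ for the Green function of a hyperbolic surface. We also give an application to the equation $\Delta u+e^u=4\pi(\delta_p+\delta_{-p})$ on tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$, with a metric of constant curvature $K\in\{1,0,-1\}$ and area $|\Sigma|$. Its Green function is determined by
\[
-\Delta G(\cdot,p)=\delta_p-\frac1{|\Sigma|},\qquad \int_\Sigma G(\cdot,p)=0 .
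\]
Given a set $P=\{p_1,\dots,p_n\}$ of $n\ge1$ distinct points, we consider
\begin{equation}\label{H}
H:=\sum_{j=1}^n m_jG(\cdot,p_j),\qquad m_j\in\mathbb R\setminus\{0\},\quad \sum_{j=1}^nm_j>0,
\end{equation}
and we put
\[
d:=-\chi(\Sigma\setminus P)=2\gamma-2+n .
\]

\noindent{\bf Definition.} {\it The multiplicity of a critical point $q$ of $H$ is its Milnor number $\mu(q):=\dim_\C\C\{x,y\}/(H_x,H_y)$, where $(x,y)$ are real analytic coordinates centered at $q$.}
\medskip

Thus $\mu(q)\geq1$, with equality exactly when $q$ is non-degenerate. Our main results are the following two theorems.

\begin{theorem}\label{thm-main}
Let $d\ge1$. Then $H$ has finitely many critical points, and
\[
\sum_q\mu(q)\in\{d,\,d+2,\,\dots,\,5d\}.
\]
The value $d$ is excluded if all $m_j>0$. Moreover, $H$ has at most $2d$ local minima. If $H$ has $5d$ distinct critical points, or if it has $2d$ local minima, then its critical points are $2d$ non-degenerate minima and $3d$ non-degenerate saddle points.
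\end{theorem}

\begin{theorem}\label{thm-sharp}
Let $\gamma\ge0$ and $n\ge1$ satisfy $d\ge1$. In each of the following cases there are $\Sigma$, $P$ and positive weights $m_j$ such that $H$ has exactly $N$ critical points, all non-degenerate:
\begin{itemize}
\item[(1)] $N=5d$;
\item[(2)] $N=d+2$;
\item[(3)] $\gamma=1$ and $N$ is any of $n+2,n+4,\dots,5n$.
\end{itemize}
\end{theorem}

The condition $d\geq 1$ omits only the sphere with one or two poles. There the bound fails: two antipodal poles with positive weights give a circle of critical points.

\subsection{The Green function $G$}
For $\im\tau>0$ let $E_\tau=\C/(\mathbb Z+\mathbb Z\tau)$, and write $G(z)=G(z;\tau)$ for its Green function with pole at $0$. The subject began with the following theorem of Lin and Wang.

\begin{Theorem}\cite{LW}\label{thm-LW}
For every $\tau$, the function $G(z;\tau)$ has $3$ or $5$ critical points.
\end{Theorem}

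Their proof uses the mean field equation. Bergweiler and Eremenko \cite{BE} found a second proof, in which the critical points are the fixed points of an anti-meromorphic map built from the Weierstrass $\zeta$ function. Recently Chen and Lin \cite{CL} extended Theorem \ref{thm-LW} to the multiple Green function on $(E_\tau)^n$, which is a different problem from ours. The case $n=1$ of our theorems extends it to every genus.

\begin{corollary}\label{cor-G}
On a closed oriented hyperbolic surface of genus $\gamma$, the function $G(\cdot,p)$ has at least $2\gamma+1$ and at most $10\gamma-5$ critical points, counted with multiplicity. For every $\gamma\ge2$, both numbers are attained with all critical points non-degenerate.
\end{corollary}

We know of no earlier bound of this kind in genus $\gamma\ge2$.

\begin{Remark}
The idea of counting solutions by Fatou's theorem is due to Khavinson and \'Swi\c{a}tek \cite{KS}. Khavinson and Neumann \cite{KN} used it to show that $r(z)=\bar z$ has at most $5k-5$ solutions if $r$ is rational of degree $k\ge2$. Rhie \cite{Rhie} showed that this is sharp, and Luce, S\`ete and Liesen \cite{LSL} showed that all solutions are non-degenerate in the extremal case. See \cite{LRZ} for a recent extension of the bound to polyanalytic polynomials.

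On the sphere our problem reduces to such an equation with $k=n-1$. Hence for $\gamma=0$ the assertions of Theorem \ref{thm-main} about \emph{distinct} critical points follow from these works. On a torus, the bound $5n$ when all critical points are non-degenerate is a direct adaptation of \cite{BE,CFL}. The new points here are the hyperbolic case, the count with multiplicity, and sharpness for all $(\gamma,n)$.
\end{Remark}

\subsection{The Green function $G_p$}
Put $\omega_0=0$, $\omega_1=1$, $\omega_2=\tau$, $\omega_3=1+\tau$ and $E_\tau[2]=\{\frac{\omega_k}2:0\le k\le3\}\subset E_\tau$. For $p\notin E_\tau[2]$, Chen, Fu and Lin \cite{CFL} studied the even function
\[
G_p(z):=\tfrac12\big(G(z+p)+G(z-p)\big).
\]
The four points of $E_\tau[2]$ are its \emph{trivial} critical points. The others are called \emph{nontrivial} and come in pairs $\pm q$.

\begin{Theorem}\cite{CFL}\label{thm-CFL}
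The function $G_p$ has $4$, $6$, $8$ or $10$ critical points, and each case occurs. For fixed $\tau$ and almost every $p$, none of them is degenerate.
\end{Theorem}

More precise results for rectangular and rhombic tori are given in \cite{CFL2,CFLS}. Conjecture A of \cite{CFL} states that $10$ critical points are always non-degenerate, and we know of no earlier proof. It is contained in the case $(\gamma,n)=(1,2)$ of Theorem \ref{thm-main}. Using the symmetry of $G_p$ we can say more.

\begin{theorem}\label{thm-Gp}
Let $p\in E_\tau\setminus E_\tau[2]$. If $G_p$ has $10$ critical points, then none of them is degenerate.

In general, let $m$ be the number of trivial critical points that are local minima, and $m'$ the number of those that are degenerate and are not local minima. Let $N_p$ be the number of nontrivial pairs $\pm q$, each counted $\mu(q)$ times. Then one of the following holds.
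\begin{itemize}
\item[(1)] $m=0$, and $(m',N_p)$ is $(0,1)$, $(0,3)$ or $(1,1)$. If $N_p=1$, the nontrivial pair consists of non-degenerate minima.
\item[(2)] $m=1$, and $(m',N_p)$ is $(0,0)$, $(0,2)$ or $(1,0)$.
\item[(3)] $m=2$, $(m',N_p)=(0,1)$, and the nontrivial pair consists of non-degenerate saddle points.
\end{itemize}
\end{theorem}

In \cite[Theorem 1.10]{CFL} the trivial critical points are assumed non-degenerate. The alternatives in (1) and (2), and the non-degeneracy in (3), are obtained there for almost every $p$. Theorem \ref{thm-Gp} has no exceptional set.

\subsection{The curvature equation}
The function $G_p$ governs the equation
\begin{equation}\label{mean}
\Delta u+e^u=4\pi(\delta_p+\delta_{-p})\quad\text{on }E_\tau .
\end{equation}

\begin{Theorem}\cite[Theorem 1.13]{CFL}\label{thm-corr}
For $p\notin E_\tau[2]$, the even solutions of \eqref{mean} are in bijection with the pairs of nontrivial critical points of $G_p$.
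\end{Theorem}

The behavior of even solutions as $p\to0$ is the subject of \cite[Theorem 1.1]{CFL}. Their number for small $p$ is known when $G$ has no degenerate critical point \cite[Theorems 3.5 and 3.6]{CFL}. On the remaining tori, which are those where blow-up occurs, \cite[Corollary 5.6]{CFL} allows up to three even solutions. We determine the number on every torus.

\begin{theorem}\label{thm-pde}
For every $\tau$ there is $\varepsilon>0$ with the following property. If $0<|p|<\varepsilon$, then \eqref{mean} has exactly one even solution when
\begin{equation}\label{cond}
\det D^2G\Big(\frac{\omega_k}2+p\Big)<0\quad\text{for }k=1,2,3,
\end{equation}
and no even solution otherwise.
\end{theorem}

We do not know whether all values between $d+2$ and $5d$ of the right parity occur when $\gamma\ge2$.

Theorem \ref{thm-main} is proved in Section \ref{sec2} and Theorem \ref{thm-sharp} in Section \ref{sec3}. Sections \ref{sec4} and \ref{sec5} contain the proofs of Theorems \ref{thm-Gp} and \ref{thm-pde}.

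\section{Upper bound for the number of critical points}\label{sec2}

In this section we assume $d\ge1$ and prove Theorem \ref{thm-main}. As in \cite{KS,KN,BE}, we turn the critical points into fixed points of an anti-holomorphic map $g$. In the hyperbolic case $g$ is defined only on the unit disk and does not preserve it, so we prove the version of Fatou's theorem that we need.

\subsection{An equivariant anti-holomorphic map}
Write $\Sigma=X/\Gamma$, where $X$ is $\hC$, $\C$ or the unit disk for $K=1,0,-1$ respectively, with the metric $4|dz|^2/(1+K|z|^2)^2$. The group $\Gamma$ acts freely, properly discontinuously and cocompactly. We lift $H$ to $X$, and call the lifts of the $p_j$ \emph{poles}. After multiplying $H$ by a positive constant we have $\Delta H=1$ away from the poles, that is,
\begin{equation}\label{lap}
H_{z\bar z}=(1+K|z|^2)^{-2}.
\end{equation}
Set
\[
L(z,w):=\frac{\bar w}{1+Kz\bar w},\qquad R(z):=L(z,z)-H_z(z).
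\]
By \eqref{lap}, $R$ is meromorphic on $X\cap\C$. Its poles are those of $H$, and they are simple. Define
\begin{equation}\label{defg}
S:=\frac{R}{1-KzR},\qquad g:=\overline S .
\end{equation}
Away from the poles, $g(z)$ is the unique point of $\hC$ satisfying
\begin{equation}\label{char}
H_z(z)=L(z,z)-L(z,g(z)).
\end{equation}
A \emph{branch point} of $g$ is a point where its local degree exceeds one, and its \emph{order} is the local degree minus one. Let $B\subset X$ be the set of branch points.

\begin{Lemma}\label{lem-g}
Formula \eqref{defg} defines a nonconstant anti-holomorphic map $g:X\to\hC$ with the following properties.
\begin{itemize}
\item[(1)] If $T$ is an orientation preserving isometry of $X$, then the map associated with $H\circ T$ is $T^{-1}\circ g\circ T$. In particular, $g$ commutes with $\Gamma$.
\item[(2)] The fixed points of $g$ are the critical points of $H$. If $K\le0$, then $g$ sends the poles to $\hC\setminus X$.
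\item[(3)] The orders of the points of $B/\Gamma$ add up to $2d$.
\end{itemize}
\end{Lemma}

\begin{proof}
(1) We have $T(z)=(az+b)/j(z)$, where $j(z)=\bar a-K\bar bz$ and $|a|^2+K|b|^2=1$. Direct computation gives $T'=j^{-2}$ and
\begin{equation}\label{inv}
1+KT(z)\overline{T(w)}=\frac{1+Kz\bar w}{j(z)\overline{j(w)}},\qquad
L(Tz,Tw)T'(z)=L(z,w)+\frac{\bar b}{j(z)} .
\end{equation}
The last term does not depend on $w$, so it cancels in \eqref{char}. This proves (1). For $K=1$ it also shows that $g$ extends anti-holomorphically to $z=\infty$.

(2) Away from the poles, the first claim follows from \eqref{char}. At a pole $p$ we have $g(p)=-1/(K\bar p)$, read as $\infty$ if $Kp=0$. This is the antipode of $p$ if $K=1$, and it lies outside $X$ if $K\le0$. So no pole is fixed. If $K\ne0$, there are at least two poles in $X$, and their images differ. If $K=0$, then $S=R$ has a simple pole. Hence $g$ is nonconstant.

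(3) By \eqref{inv}, the expression $dz\,d\bar w/(1+Kz\bar w)^2$ is unchanged when the same $T$ is applied to $z$ and $w$. Putting $w=g(z)$, we see that
\[
Q:=\frac{S'}{(1+KzS)^2}\,dz^2=(R'+KR^2)\,dz^2
\]
descends to a nonzero meromorphic quadratic differential on $\Sigma$. Move a given point of $X$ to $0$ by an isometry. If it is not a pole, then $S(0)$ is finite, and the branching order of $g$ there is $\operatorname{ord}_0Q$. If it is a pole, then $1/S=1/R-Kz$ vanishes at $0$ and
\[
(1/S)'=-(R'+KR^2)/R^2,
\]
so the branching order is $\operatorname{ord}_0Q+2$. The divisor of $Q$ has degree $4\gamma-4$, so the total is $4\gamma-4+2n=2d$.
\end{proof}

For $K=-1$, the function $S$ is an analogue of the equivariant function $z+kF/F'$ of a modular form $F$ of weight $k$; see \cite{SS}. For $K=1$, the Riemann--Hurwitz formula shows that $S$ is rational of degree $d+1\ge2$.

\begin{Lemma}\label{lem-proper}
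Let $V$ be a relatively compact domain in $X$, and let $W$ be a component of $g^{-1}(V)$. Then $g:W\to V$ is proper, and hence onto. Consequently $g$ is a covering map over $X\setminus g(B)$.
\end{Lemma}

\begin{proof}
For the first claim it suffices to show that $W$ is relatively compact in $X$. This is clear if $K=1$.

Let $K\le0$, and suppose that $z_k\in W$ leaves every compact subset of $X$. After passing to a subsequence, there are distinct $T_k\in\Gamma$ with $T_kz_k\to x\in X$. The sets $T_kV$ are isometric to $V$ and leave every compact subset of $X$, so their spherical diameters tend to $0$. They contain the points $g(T_kz_k)$, which tend to $g(x)$.

Choose a disk $D\Subset X$ around $x$ with $g(x)\notin g(\partial D)$. For large $k$ the set $T_kV$ misses $g(\partial D)$, so the connected set $T_kW$ misses $\partial D$. It contains $T_kz_k\in D$, and therefore $W\subset T_k^{-1}D$ for one such $k$. This contradicts the choice of the sequence.

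By Lemma \ref{lem-g}, $g(B)\cap X$ is a finite union of $\Gamma$-orbits, so it is closed and discrete in $X$. If $V$ is a small disk that misses it, then each $g:W\to V$ is a proper local homeomorphism, hence a homeomorphism.
\end{proof}

\subsection{Degenerate critical points}
Let $h:=g\circ g$, which is a holomorphic map $g^{-1}(X)\to\hC$. Let $q$ be a critical point of $H$, and move it to $0$. Near $0$, \eqref{char} reads
\begin{equation}\label{grad}
H_z=\frac{\bar z-S(z)}{(1+K|z|^2)(1+KzS(z))}.
\end{equation}
Hence $\det D^2H(0)=4(1-|S'(0)|^2)$, while $h'(0)=|S'(0)|^2$. Since $\Delta H>0$, the point $q$ is a non-degenerate minimum if $|S'(0)|<1$, and a non-degenerate saddle point if $|S'(0)|>1$. If $q$ is degenerate, we rotate the coordinate so that $S'(0)=1$, that is,
\begin{equation}\label{norm}
g(z)=\bar z+O(|z|^2).
\end{equation}
We write $\deg(q)$ for the local degree of $\nabla H$ at $q$, and define
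\[
\kappa(q):=\tfrac12\big(\mu(q)+\deg(q)\big).
\]
Thus $\kappa=1$ at a non-degenerate minimum and $\kappa=0$ at a non-degenerate saddle point. The next lemma gives the dynamical meaning of $\kappa$ at a degenerate point. Related index computations appear in \cite{LS}, and the parabolic case for one pole on a torus is discussed in \cite{BE,BMMS}.

\begin{Lemma}\label{lem-local}
Let $q=0$ be degenerate and assume \eqref{norm}. Then $\mu=\mu(q)$ is finite, and
\[
h(z)=z+bz^{\mu}+O(z^{\mu+1}),\qquad b\in\mathbb R\setminus\{0\}.
\]
The attracting directions of $h$, namely the unit vectors $v$ with $bv^{\mu-1}<0$, form exactly $\kappa(q)\geq1$ orbits under $v\mapsto\bar v$. Moreover $\deg(q)\in\{-1,0,1\}$, and $\deg(q)=1$ if and only if $q$ is a local minimum.
\end{Lemma}

\begin{proof}
{\bf Step 1.} We show that $h$ is not the identity near $0$.

If $K=1$, then $h$ is rational of degree $(d+1)^2>1$. If $K\le0$, take a domain $V\Subset X$ containing $0$ and a pole $p$. Let $W$ be the component of $g^{-1}(V)$ containing $0$. By Lemma \ref{lem-proper}, $h$ takes the value $g(p)\notin X$ on $W$, and the identity theorem gives the claim. So $h(z)=z+bz^\ell+\cdots$ with $b\ne0$ and $\ell\ge2$.

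{\bf Step 2.} We show that $\mu=\ell$.

Put $S^*(w)=\overline{S(\bar w)}$, so that $h=S^*\circ S$. Treat $z$ and $w=\bar z$ as independent variables. By \eqref{grad} and its conjugate, the ideal $(H_x,H_y)$ is generated by $w-S(z)$ and $z-S^*(w)$. The quotient algebra is therefore $\C\{z\}/(z-h(z))$, which has dimension $\ell$.

{\bf Step 3.} We compute $\deg(q)$.

By \eqref{grad}, it is the local degree of $\phi(z):=z-g(z)=2iy+O(|z|^2)$, where $z=x+iy$. With $\eta:=\im\phi$, the pair $(x,\eta)$ is a positively oriented coordinate system. On the curve $\eta=0$ we have $z=x+O(x^2)$, and $\delta(x):=g(z)-z=O(x^2)$ is real. On this curve
\[
h(z)-z=g(z+\delta)-g(z)+\delta=(2+O(x))\,\delta .
\]
Hence $\delta(x)=\frac b2x^\mu(1+O(x))$, and in particular $b$ is real.

Now $\phi=-\delta(x)+\eta\,\beta(x,\eta)+i\eta$ with $\beta$ real and continuous. Replacing $\beta$ by $t\beta$, $0\le t\le1$, creates no new zeros. Thus $\deg(q)=0$ if $\mu$ is even, and $\deg(q)=-\operatorname{sign}b$ if $\mu$ is odd.

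In every case, exactly $1+\deg(q)$ of the two vectors $\pm1$ are attracting directions. There are $\mu-1\geq1$ attracting directions in all, so the number of orbits is $\frac12(\mu-1+1+\deg(q))=\kappa(q)$.

Finally, $D^2H(0)$ has one positive and one zero eigenvalue. By the splitting lemma, $H=H(0)+\xi_2^2\pm \xi_1^{\mu+1}$ in suitable coordinates. The degree is $1$ exactly when $\mu$ is odd and the sign is $+$, that is, when $q$ is a local minimum.
\end{proof}

\subsection{Basins and branch points}
To each fixed point $q\in X$ of $g$ we attach $\kappa(q)$ sets, called \emph{basins}. We use the coordinate above, in which $q=0$.
\begin{itemize}
\item If $q$ is a non-degenerate minimum, its basin consists of the $z\in X$ whose iterates $g^k(z)$ all lie in $X$ and tend to $0$.
\item If $q$ is degenerate, there is one basin for each orbit $\{v,\bar v\}$ of attracting directions. It consists of the $z\in X$ whose iterates $g^k(z)$ all lie in $X\setminus\{0\}$ and tend to $0$, with $h^k(z)/|h^k(z)|$ tending to $v$ or to $\bar v$.
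\end{itemize}
Distinct basins are disjoint. Every basin $\mathcal A$ satisfies $g^{-1}(\mathcal A)=\mathcal A$; in the second case this uses \eqref{norm}.

\begin{Lemma}\label{lem-fatou}
Every basin contains a branch point of $g$.
\end{Lemma}

\begin{proof}
We adapt Fatou's classical argument. Suppose that $\mathcal A\cap B=\emptyset$. Then also $\mathcal A\cap g(B)=\emptyset$, and if $q$ is a non-degenerate minimum, then $0<h'(0)<1$.

By the local theorems of Koenigs and Leau--Fatou \cite[\S8 and \S10]{Mil}, there is an injective holomorphic map $\psi:\Omega\to\mathcal A$ with
\begin{equation}\label{conj}
h\circ\psi=\psi\circ A .
\end{equation}
In the non-degenerate case, $\Omega$ is a disk centered at $0$ and $A(t)=h'(0)t$. In the degenerate case, $\Omega$ is a right half plane, $A(t)=t+1$, and $\psi$ is the inverse Fatou coordinate for the direction $v$. The domains $\Omega_k:=A^{-k}(\Omega)$ are simply connected and increase to $\C$.

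Suppose that $\psi$ has been extended to a holomorphic map $\Omega_k\to\mathcal A$ satisfying \eqref{conj}. By Lemma \ref{lem-proper}, the map $\psi\circ A:\Omega_{k+1}\to\mathcal A$ has a lift through $g$ that agrees with $g\circ\psi$ on $\Omega_k$. This lift takes values in $g^{-1}(\mathcal A)=\mathcal A$. So it has in turn a lift through $g$ that agrees with $\psi$ on $\Omega_k$. The second lift is holomorphic, and it extends $\psi$ and \eqref{conj} to $\Omega_{k+1}$.

By induction we obtain $\psi:\C\to\mathcal A$. It is injective, because $h^k\circ\psi=\psi\circ A^k$ is injective on $\Omega_k$. Hence $\psi$ is a M\"obius transformation and omits only one point of $\hC$. If $K\le0$, this is impossible, since $\mathcal A$ contains neither $\infty$ nor any pole. If $K=1$, then \eqref{conj} shows that $h$ has degree one, which is also impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
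The critical points are isolated by Lemma \ref{lem-local}, and $|\nabla H|\to\infty$ at the poles. So there are finitely many of them on $\Sigma$. The field $\nabla H$ has index $1$ at each pole, whatever the sign of $m_j$. The Poincar\'e--Hopf theorem gives
\begin{equation}\label{PH}
\sum_q\deg(q)=-d,\qquad\text{and hence}\qquad\sum_q\mu(q)=d+2\sum_q\kappa(q).
\end{equation}

Choose one lift of each critical point, and one branch point in each basin of that lift. Suppose that two chosen branch points satisfy $c'=Tc$ with $T\in\Gamma$. The limits of their orbits satisfy $q'=Tq$, so $q'=q$ by the choice of lifts. Since $\Gamma$ acts freely, $T$ is the identity. Thus $c=c'$, and the two basins coincide. With Lemma \ref{lem-g}(3) we obtain
\begin{equation}\label{key}
\sum_q\kappa(q)\le\#(B/\Gamma)\le2d .
\end{equation}
Each $\kappa(q)$ is a nonnegative integer, so the first assertion follows from \eqref{PH} and \eqref{key}.

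A local minimum has $\kappa\ge1$, with equality only if it is non-degenerate. So there are at most $2d$ local minima. If all $m_j>0$, then $H$ attains its minimum, and $\sum\mu(q)\ge d+2$.

If there are $2d$ local minima, then by \eqref{key} they are non-degenerate and all other critical points have $\kappa=0$. These are non-degenerate saddle points, and \eqref{PH} shows that there are $3d$ of them. If there are $5d$ distinct critical points, then each has $\mu=1$, and \eqref{PH} shows that $2d$ of them are minima.
\end{proof}

\section{Examples attaining the bounds}\label{sec3}

In this section we prove Theorem \ref{thm-sharp}. All weights are positive. We call $H$ \emph{extremal} if it has $2d$ local minima. By Theorem \ref{thm-main}, it then has exactly $5d$ critical points, all non-degenerate. So for part (1) we only have to produce minima.

Suppose that $H$ is invariant under a rotation of order $3$ about a point $o\notin P$. Center the coordinate $z$ at $o$ and normalize $H$ by \eqref{lap}. The Taylor series of $H$ contains only monomials $z^j\bar z^k$ with $j\equiv k\pmod 3$, so
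\begin{equation}\label{taylor}
H(z)=H(0)+|z|^2+\re(cz^3)+O(|z|^4)
\end{equation}
for some $c\in\C$. In particular, $o$ is a non-degenerate minimum. We also recall that
\begin{equation}\label{reg}
4\pi G(z,a)=-\log|z-a|^2+\rho(z,a),
\end{equation}
with $\rho$ smooth near $(0,0)$.

\subsection{Symmetric examples}

\begin{Lemma}\label{lem-base}
Let $n=3$ if $\gamma=0$, and $n=1$ if $\gamma\ge1$. On some surface of genus $\gamma$ there are an extremal $H$ with $n$ poles and an orientation preserving isometry $\sigma$ of order $3$, such that $H\circ\sigma=H$ and $\sigma$ has at least two fixed points outside $P$.
\end{Lemma}

\begin{proof}
{\bf Case 1.} $\gamma\le1$. On the sphere, put equal weights at the cube roots of unity. On $E_\tau$ with $\tau=e^{\pi i/3}$, take $H=G$. The map $\sigma(z)=e^{2\pi i/3}z$ fixes $0,\infty$ in the first example and $\pm\frac{1+\tau}3$ in the second. By \eqref{taylor} this gives $2=2d$ minima.

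{\bf Case 2.} $\gamma\ge2$. Take three copies $\Pi_k$, $k\in\mathbb Z/3$, of an oriented $(\gamma+1)$-gon, cut by diagonals into $\gamma-1$ triangles. Let $v_0^k,\dots,v_{\gamma+1}^k=v_0^k$ be the vertices of $\Pi_k$ in cyclic order. Take also oriented triangles $D_1,\dots,D_{\gamma+1}$, with sides numbered cyclically by $\mathbb Z/3$. Choose signs $\epsilon_1,\dots,\epsilon_{\gamma+1}\in\{\pm1\}$ whose sum is not divisible by $3$.

Glue the side $v_{j-1}^kv_j^k$ of $\Pi_k$ to the side of $D_j$ numbered $\epsilon_jk$, reversing the boundary orientations. The result is a closed connected oriented surface. The corners of $D_j$ identify $v_{j-1}^k$ with $v_j^{k+\epsilon_j}$. By the choice of signs, all vertices become a single point $p$. There are $3(\gamma-1)+\gamma+1=4\gamma-2$ triangles and $6\gamma-3$ edges, so the genus is $\gamma$.

Make each triangle an equilateral hyperbolic triangle with angles $2\pi/(12\gamma-6)$. The total angle at $p$ is $2\pi$, so we obtain a smooth hyperbolic surface $\Sigma=X/\Gamma$. The shift $\Pi_k\to\Pi_{k+1}$ extends to an isometry $\sigma$ of order $3$, which rotates each $D_j$ about its center and fixes $p$. Let $H=G(\cdot,p)$.

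The triangles lift to a tiling of $X$ whose vertices are the poles. Adjacent tiles are mirror images, so the tiling is determined by any one tile. It is therefore preserved by a rotation $T$ of order $3$ about the center of any tile. Hence $H\circ T-H$ is harmonic on $X$, and it is invariant under $\Gamma\cap T^{-1}\Gamma T$.

The group $\Gamma$ has finitely many orbits of tiles, so it has finite index in the symmetry group of the tiling. The same then holds for $\Gamma\cap T^{-1}\Gamma T$, which is thus cocompact. So $H\circ T-H$ is constant, and it vanishes at the fixed point of $T$. By \eqref{taylor}, the centers of all $4\gamma-2=2d$ triangles are minima of $H$.
\end{proof}

\subsection{Adding poles}
Part (1) of the next lemma is Rhie's device of adding a small mass \cite{Rhie}; see also \cite{SLL}. It uses up the center of symmetry. Part (2) keeps that center free, so it can be repeated.

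\begin{Lemma}\label{lem-insert}
Let $H$ be extremal and invariant under an orientation preserving isometry $\sigma$ of order $3$, and let $o\notin P$ be fixed by $\sigma$. Then we can obtain a new $\sigma$-invariant extremal function by adding either
\begin{itemize}
\item[(1)] one pole at $o$, or
\item[(2)] three poles, different from $o$ and arbitrarily close to it.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{taylor} and \eqref{defg}, $S(z)=-\frac32cz^2+O(z^3)$. Since $H$ is extremal, equality holds throughout \eqref{key}, so every branch point has order one. Hence $c\ne0$.

For small $r>0$ and complex $t$ with $|t|\le3|c|$, let $a_1,a_2,a_3$ be the roots of $a^3=r^4t$, and put
\[
H_{r,t}:=H+\frac{4\pi r^2}3\sum_{k=1}^3G(\cdot,a_k).
\]
This function is $\sigma$-invariant and depends continuously on $t$. All estimates below are uniform in $t$. For small $r$, the $2d-1$ minima of $H$ other than $o$ persist, because they are non-degenerate.

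{\bf Step 1.} We reduce the search for further minima to one variable.

The function $\frac13\sum_k\rho(z,a_k)$ has uniformly bounded derivatives near $0$. It is $\sigma$-invariant, so its gradient vanishes at $0$. Therefore \eqref{taylor} and \eqref{reg} give
\[
F(w):=r^{-2}H_{r,t}(rw)=C_{r,t}+|w|^2-\log|w|^2+r\re\Big(cw^3+\frac{2t}{3w^3}\Big)+O(r^2)
\]
in $C^2(\{\frac12\le|w|\le2\})$, where $C_{r,t}$ is a constant.

For each $\theta$, the function $s\mapsto F(se^{i\theta})$ has positive second derivative on $[\frac12,2]$. Its minimum point $s(\theta)=1+O(r)$ depends smoothly on $\theta$. Its minimum value
\begin{equation}\label{V}
U(\theta):=F(s(\theta)e^{i\theta})=C_{r,t}+1+r\re\big((c+\tfrac23\bar t)e^{3i\theta}\big)+O(r^2)
\end{equation}
has period $2\pi/3$. Critical points of $U$ give critical points of $H_{r,t}$, and local minima give local minima. In particular $U'$ has finitely many zeros on the circle, by Theorem \ref{thm-main}.

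{\bf Step 2.} We prove (1).

Take $t=0$. By periodicity $U$ has at least three minima on the circle. So $H_{r,0}$ has at least $2d-1+3=2(d+1)$ local minima, and it is extremal.

{\bf Step 3.} We prove (2).

By \eqref{V}, the continuous function
\[
I(t):=\frac1{\pi r}\int_0^{2\pi}U(\theta)e^{-3i\theta}\,d\theta=c+\tfrac23\bar t+O(r)
\]
has winding number $-1$ along the circle $|t+\frac32\bar c|=|c|$ when $r$ is small. So it vanishes at some $t$ inside this circle, and this $t$ is nonzero.

For this $t$, the $2\pi$-periodic function $f(\vartheta):=U'(\vartheta/3)$ is orthogonal to $1$, $\cos\vartheta$ and $\sin\vartheta$. By the Sturm--Hurwitz argument it changes sign at least four times per period. Indeed, it changes sign because its mean is zero. If it did so only at $\vartheta_1$ and $\vartheta_2$, it could not be orthogonal to $\sin\frac{\vartheta-\vartheta_1}2\sin\frac{\vartheta-\vartheta_2}2$, which is a trigonometric polynomial of degree one.

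Thus $U$ has at least six local minima on the circle. The point $o$ is not a pole of $H_{r,t}$, so by symmetry it is also a minimum. In total there are at least $2d-1+6+1=2(d+3)$ local minima, and $H_{r,t}$ is extremal.
\end{proof}

The smaller numbers come from two simpler perturbations, whose planar versions are used in \cite{BHJR,SLL}. We call a non-degenerate minimum \emph{round} if the two eigenvalues of its Hessian are equal.

\begin{Lemma}\label{lem-small}
Let $H$ have only non-degenerate critical points, where now $d\le0$ is allowed. Let $o\notin P$ and $H_\varepsilon:=H+4\pi\varepsilon G(\cdot,o)$. In each of the following cases, all critical points of $H_\varepsilon$ are non-degenerate for small $\varepsilon>0$.
\begin{itemize}
\item[(1)] The point $o$ is not critical. Then $H_\varepsilon$ has as many minima as $H$.
\item[(2)] The point $o$ is a minimum that is not round. Then $H_\varepsilon$ has one more minimum than $H$.
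\end{itemize}
\end{Lemma}

\begin{proof}
Outside a small fixed disk about $o=0$, the critical points persist with their types and no new ones appear. Inside it, a critical point satisfies $H_z=\varepsilon/z+O(\varepsilon)$, so $|zH_z|$ is comparable to $\varepsilon$.

In case (1), $|z|$ is then comparable to $\varepsilon$. Up to additive constants, $\varepsilon^{-1}H_\varepsilon(\varepsilon w)$ converges in $C^2_{\rm loc}(\C\setminus\{0\})$ to $2\re(H_z(0)w)-\log|w|^2$. The only critical point of the limit is a non-degenerate saddle point.

In case (2), $|z|$ is comparable to $\sqrt\varepsilon$. After a rotation, $\varepsilon^{-1}H_\varepsilon(\sqrt\varepsilon(x+iy))$ converges in the same sense to
\[
\lambda_1x^2+\lambda_2y^2-\log(x^2+y^2),\qquad0<\lambda_1<\lambda_2 .
\]
Its critical points are the non-degenerate minima $(\pm\lambda_1^{-1/2},0)$ and the non-degenerate saddle points $(0,\pm\lambda_2^{-1/2})$. In both cases the implicit function theorem gives the claim.
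\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
By \eqref{PH}, if all critical points are non-degenerate and $N^+$ of them are minima, then $N=d+2N^+$.

(1) Start from Lemma \ref{lem-base}, and let $o_1,o_2\notin P$ be fixed points of $\sigma$. Apply Lemma \ref{lem-insert}(2) at $o_1$ a total of $k\ge0$ times. Then apply Lemma \ref{lem-insert}(1) at none, one or both of $o_1,o_2$. This adds $3k$, $3k+1$ or $3k+2$ poles, so every $n$ is reached.

(2) We need $N^+=1$. By Lemma \ref{lem-small}(1), it suffices to find an example with one pole. On the sphere, the only critical point of $G(\cdot,p)$ is a non-degenerate minimum at the antipode.

For $\gamma\ge1$, identify the opposite sides of a regular $4\gamma$-gon with angles $\pi/(2\gamma)$, and let $p$ be its center. The rotation of the polygon induces an isometry of order $4\gamma$, which fixes $p$ and the single vertex $o$. Center the coordinate at $o$. By Lemma \ref{lem-g}(1), $S(\lambda z)=\bar\lambda S(z)$ whenever $\lambda^{4\gamma}=1$, so $S(z)=O(z^{4\gamma-1})$. Thus $o$ is a non-degenerate minimum, and it is a branch point of order at least $4\gamma-2=2d$. Hence $\#(B/\Gamma)=1$. By \eqref{key}, all other critical points are non-degenerate saddle points.

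(3) We first find a torus on which $G$ has two minima, not both round. Let $\mathcal O$ be the set of $\tau$ for which $G(\cdot;\tau)$ has two local minima. These minima are non-degenerate by Theorem \ref{thm-main}, so $\mathcal O$ is open. It contains $e^{\pi i/3}$, and by the proof of (2) it does not contain $i$. So some sequence $\tau_k\in\mathcal O$ tends to a point $\tau_0\notin\mathcal O$ of the upper half plane.

If both minima were round for all $k$, their Hessians would equal $(2\im\tau_k)^{-1}$ times the identity. Along a subsequence they would converge to non-degenerate minima of $G(\cdot;\tau_0)$. These limits would be distinct, by the uniqueness part of the implicit function theorem. This contradicts $\tau_0\notin\mathcal O$.

Now pull back such a $G$ by a covering of tori of degree $k$. We obtain an extremal function with $k$ poles and $N^+=2k$, which has a minimum that is not round. Lemma \ref{lem-small}(2) then gives $N^+=2k+1$ with $k+1$ poles. Lemma \ref{lem-small}(1) raises the number of poles to $n$ without changing $N^+$. Together with (2), this realizes every $N^+\in\{1,\dots,2n\}$.
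\end{proof}

\section{Counting the critical points of $G_p$}\label{sec4}

In this section we refine \eqref{key} for $G_p$ by using its symmetry.

\begin{proof}[Proof of Theorem \ref{thm-Gp}]
Here $K=0$ and $d=2$, so the first assertion follows from Theorem \ref{thm-main}.

By Lemma \ref{lem-g}(1), $g$ commutes with the group $\Gamma'$ of maps $z\mapsto\pm z+\omega$, $\omega\in\mathbb Z+\mathbb Z\tau$. In particular $S'$ is an even elliptic function, so a branch point in $E_\tau[2]$ has even order. Each $\Gamma'$-orbit in $B$ therefore contributes at least $2$ to the total order $4$. Hence $\#(B/\Gamma')\le2$.

Exactly $m+m'$ trivial critical points have $\kappa\ge1$. For each of them, choose a lift and one branch point in one of its basins. For each nontrivial pair, choose a lift of one member and a branch point in each of its basins. A nontrivial critical point has trivial stabilizer in $\Gamma'$. So, as in the proof of \eqref{key}, the chosen branch points are pairwise inequivalent under $\Gamma'$. Thus
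\begin{equation}\label{sym}
m+m'+\kappa_p\le2,\qquad\text{where }\kappa_p:=\sum_{\text{pairs }\pm q}\kappa(q).
\end{equation}

The field $\nabla G_p$ is odd about each trivial critical point, so its local degree there is odd. By Lemma \ref{lem-local} and the discussion before it, this degree is $1$ at a local minimum and $-1$ otherwise. Hence \eqref{PH} gives
\begin{equation}\label{sym2}
\sum_{\text{pairs }\pm q}\deg(q)=1-m,\qquad N_p=2\kappa_p+m-1 .
\end{equation}

If $m=0$, then $N_p\geq0$ forces $\kappa_p\ge1$, so $(m',\kappa_p)$ is $(0,1)$, $(0,2)$ or $(1,1)$ by \eqref{sym}. If $m=1$, then $(m',\kappa_p)$ is $(0,0)$, $(0,1)$ or $(1,0)$. If $m=2$, then $m'=\kappa_p=0$. In each case \eqref{sym2} gives the stated value of $N_p$. When $N_p=1$, the nontrivial pair is non-degenerate and has degree $1-m$, which determines its type.
\end{proof}

\section{Application to the curvature equation}\label{sec5}

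In this section we use the count with multiplicity to control $G_p$ as $p\to0$.

\begin{proof}[Proof of Theorem \ref{thm-pde}]
By Theorem \ref{thm-corr}, we have to count the nontrivial pairs of $G_p$.

{\bf Step 1.} We show that $\sum_q\mu(q)\le6$ for $G_p$ when $p\neq0$ is small.

Near $0$, the function $G+\frac1{4\pi}\log|z|^2$ is smooth and even. Hence
\[
-4\pi\,\partial_zG_p(z)=\frac z{z^2-p^2}+O(|z|),
\]
uniformly for small $z$ and $p$. So there is $\delta>0$ such that, for $0<|p|<\delta$, the only critical point of $G_p$ in $|z|\le\delta$ is $0$. For small $p$ it is a non-degenerate saddle point, because $|\partial_z^2G_p(0)|\to\infty$ as $p\to0$ while $\Delta G_p(0)$ is constant.

Outside this disk $G_p\to G$ smoothly. Near each critical point of $G$, the complexified gradients also converge uniformly. An isolated zero of multiplicity $\mu$ of a holomorphic map $\C^2\to\C^2$ splits under a small perturbation into zeros of total multiplicity $\mu$ \cite[\S5]{AGV}. By Theorem \ref{thm-main} applied to $G$, the nonzero critical points of $G_p$ therefore have total multiplicity at most $5$.

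{\bf Step 2.} We decide when a nontrivial pair exists.

By Step 1 there is at most one such pair, and if it exists, all six critical points are non-degenerate. Note that $D^2G_p(\frac{\omega_k}2)=D^2G(\frac{\omega_k}2+p)$.

If \eqref{cond} holds, then $m=0$, and a nontrivial pair exists by Theorem \ref{thm-Gp}.

Conversely, suppose that one exists. Then $N_p=1$, so $m\in\{0,2\}$. For $G$ itself the total branching order is $2$, and the pole is not a branch point. The proof of \eqref{sym} then shows that at most one half period has $\kappa\ge1$. So at least two half periods are non-degenerate saddle points of $G$, and they remain so for $G_p$ when $p$ is small. Since $0$ is also a saddle point, $m\le1$. Thus $m=0$, and all trivial critical points are non-degenerate saddle points. This gives \eqref{cond}.
\end{proof}

\end{document}
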